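\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}
\usepackage[inner=1in, outer=1in, bottom=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cp}{\operatorname{cp}}
\newcommand{\lh}{\operatorname{lh}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\Ult}{\operatorname{Ult}}
\newcommand{\Col}{\operatorname{Col}}
\newcommand{\otp}{\operatorname{otp}}
\newcommand{\res}{\mathbin{\upharpoonright}}
\newcommand{\cat}{{}^{\frown}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}

\title{Force to make a strongly compact cardinal supercompact}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper shows how to increase large cardinal strength by forcing. Assume the cofinal branch hypothesis of Martin and Steel for nice iteration trees which are shorter than their critical points. We prove that every strongly compact limit of Woodin cardinals is then supercompact in a forcing extension. Consequently, if the unique branch hypothesis for countable nice trees is a theorem of ZFC, then a strongly compact limit of Woodin cardinals is equiconsistent with a supercompact cardinal. The forcing itself needs no branch hypothesis. It makes $\kappa$ supercompact whenever, for every $\lambda$, there is an embedding $j:V\to N$ with critical point $\kappa$ and $j(\kappa)>\lambda$ such that $j''\lambda$ is generic over $N$ for a forcing of size less than $j(\kappa)$. As a second application, we prove in ZFC that if $\omega_1$ is supercompact in the Solovay model at $\kappa$, then $\kappa$ is supercompact in a forcing extension of the ground model.
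\end{abstract}

\maketitle
\tableofcontents

\section{\textbf{Introduction}}

Forcing can make a large cardinal smaller with great precision. In \cite{Carmody}, cardinals are lowered to prescribed degrees of inaccessibility, Mahloness, Mitchell rank and supercompactness. A theorem of Magidor recalled there removes the supercompactness of a cardinal and leaves it strongly compact. The purpose of this paper is to go the other way: we start with a strongly compact cardinal and look for a forcing which makes it supercompact. The usual iterations cannot do this. An extension with the $\delta$ approximation and cover properties has no new supercompact cardinals above $\delta$ \cite{Hamkins}, and it does not even raise Mitchell ranks there \cite{Carmody}. Forcing can restore a property which an earlier forcing removed \cite{Kunen}, but this gives no information about consistency strength.

The problem behind the paper is whether strongly compact and supercompact cardinals are equiconsistent. It has been open since the two notions were separated by Menas \cite{Menas} and Magidor \cite{Magidor}. The lower bounds known for strong compactness come from inner model theory by way of failures of square, as in \cite{JSSS}, and they are below a superstrong cardinal. Failures of square alone cannot give much more \cite{BLS}. Two conditional results go further. Neeman and Steel \cite{NS2} assume an iterability hypothesis, the strategic branch hypothesis, and obtain an inner model with a subcompact cardinal from failures of square at a Woodin cardinal. This applies to a strongly compact Woodin cardinal, but subcompactness is weaker than $2^\kappa$-supercompactness. Goldberg \cite{Goldberg} proves from the Ultrapower Axiom that the least strongly compact cardinal is supercompact. That axiom can be destroyed by forcing, so it is not a candidate for a theorem of ZFC.

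Our main theorem reaches full supercompactness from an iterability hypothesis about short extenders, and it builds no canonical inner model. The hypothesis, which we call short CBH, is the cofinal branch hypothesis of \cite{MS} restricted to nice trees whose length is less than their critical points. Theorem \ref{main} says:
\begin{quote}
\textit{Assume short CBH. If $\kappa$ is a strongly compact limit of Woodin cardinals, then $\kappa$ is supercompact in a $\kappa^+$-c.c.\ forcing extension.}
\end{quote}
Every supercompact cardinal is a strongly compact limit of Woodin cardinals. So the two notions are equiconsistent if ZFC proves short CBH, and in particular if ZFC proves the unique branch hypothesis for countable nice trees.

This is not an unconditional solution of the equiconsistency problem, since we use both the Woodin cardinals and the branch hypothesis. No model is known in which short CBH fails; the counterexamples of Woodin and of \cite{NS1} use extenders which are not nice. On the other hand, short CBH has not been proved, and it is not known to be consistent with the large cardinals considered here.

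Section 2 is about Woodin cardinals. It states the branch hypotheses and proves the version we need of Woodin's theorem that any set can be made generic over an iterate of an iterable model.

Section 3 is about strongly compact cardinals. A $\lambda$-strong compactness embedding $j$ only covers $j''\lambda$ by a small set in its target model. We iterate the target model until $j''\lambda$ becomes generic over it. Strong compactness is used a second time, to get from short CBH to the long iterations which this requires. We call the resulting property of $\kappa$ latent supercompactness.

Section 4 contains the forcing, and is carried out in ZFC. Its theorem is that every latently supercompact cardinal is supercompact in a forcing extension. The forcing is a Radin forcing in which the measures at the points of the generic sequence need not exist in the ground model. Each point brings along a forcing which adds its filter of large sets.

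Section 5 puts these together and draws the consequences. It ends with an application which needs no branch hypothesis, a converse to Takeuti's theorem on the supercompactness of $\omega_1$ in the Solovay model.

\section{\textbf{Woodin cardinals}}

The results in this section are known, and we give them in the form needed later. An extender $E$ with critical point $\cp(E)=\mu$ and length $\lh(E)=\nu$ is \textit{nice} if $\mu<\nu<i_E(\mu)$, $V_\nu\subseteq\Ult(V,E)$, and $\nu$ is inaccessible but not measurable. We index $E$ by $V_\nu$. Thus the ultrapower consists of the sets $[a,f]_E=i_E(f)(a)$, where $a\in V_\nu$ and $f$ is a function on $V_\mu$, and $E$ can be regarded as a subset of $V_\nu$. Inner models are definable from a parameter and satisfy ZFC.

A \textit{nice tree} $\T$ of length $\eta$ on an inner model $M$ consists of a tree order $<_\T$ on $\eta$, transitive models $M_\alpha$ for $\alpha<\eta$, commuting embeddings $i_{\alpha\beta}:M_\alpha\to M_\beta$ for $\alpha\le_\T\beta$, and extenders $E_\alpha$ for $\alpha+1<\eta$, such that:
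\begin{enumerate}
\item $M_0=M$, each $E_\alpha$ is nice in $M_\alpha$, and the lengths $\lh(E_\alpha)$ are strictly increasing;
\item the $<_\T$-predecessor of $\alpha+1$ is the least $\beta$ with $\cp(E_\alpha)<\lh(E_\beta)$, and $i_{\beta,\alpha+1}$ is the ultrapower map from $M_\beta$ to $M_{\alpha+1}=\Ult(M_\beta,E_\alpha)$;
\item for limit $\alpha$, the $<_\T$-predecessors of $\alpha$ form a club in $\alpha$, and $M_\alpha$ is the direct limit along them.
\end{enumerate}
The tree need not belong to $M$. A \textit{putative} nice tree is defined in the same way, except that its last model, if it has one, may be ill-founded. We use two standard facts \cite{MS}. If $\beta\le\alpha$, then $M_\beta$ and $M_\alpha$ have the same sets of rank less than $\lh(E_\beta)$. If $\varepsilon+1\le_\T\alpha$, then $i_{\varepsilon+1,\alpha}$ fixes all sets of rank less than $\lh(E_\varepsilon)$.

A tree is \textit{above} $\gamma$ if all its extenders have critical point greater than $\gamma$. It is \textit{short} if it is above its own length. A cofinal branch is \textit{well-founded} if the direct limit along it is well-founded. This is automatic when the length has uncountable cofinality.

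\begin{definition}
An inner model $M$ is iterable for a class of putative nice trees on $M$ if
\begin{enumerate}
\item every tree of limit length in the class has a cofinal well-founded branch, and
\item every tree in the class whose length has the form $\alpha+2$ has a well-founded last model.
\end{enumerate}
Short CBH is the statement that $V$ is iterable for short trees. UBH is the statement that every nice tree on $V$ of countable limit length has at most one cofinal well-founded branch. Generic UBH is the statement that UBH holds in every set forcing extension.
\end{definition}

Martin and Steel proved that UBH implies that $V$ is iterable for countable trees; see \cite[\S5]{MS}, and \cite[Chapter 4]{Steel2} for the setting of nice trees. The following consequence is folklore. We use it only for Corollary \ref{equicon}.

\begin{lemma}\label{ubh}
Generic UBH implies short CBH.
\end{lemma}

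\begin{proof}
Let $\T$ be a short putative nice tree on $V$ of length $\eta$, and let $h\subseteq\Col(\omega,\eta)$ be $V$-generic. This forcing is smaller than all the critical points. So the extenders lift, and $\T$ becomes a countable putative nice tree on $V[h]$ with models $M_\alpha[h]$. Apply the theorem of Martin and Steel in $V[h]$. If $\eta=\alpha+2$, the last model is well-founded. If $\eta$ is a limit, there is exactly one cofinal well-founded branch in $V[h]$, and it belongs to $V$ by the homogeneity of the collapse.
\end{proof}

The next theorem is due to Woodin; see \cite[\S7.2]{Steel1}. It is usually stated for countable mice, so we include a proof.

\begin{theorem}[Woodin]\label{woodin}
Suppose $\delta$ is Woodin in an inner model $M$, $\gamma<\delta$, and $M$ is iterable for trees above $\gamma$ of length at most $|\delta|^+$, computed in $V$. Then for every $x\subseteq\gamma$ there are, in $V$, an elementary embedding $i:M\to N$ fixing all ordinals $\le\gamma$, a poset $\Q\in N$ with $\Q\subseteq V^N_{i(\delta)}$, and an $N$-generic filter $g\subseteq\Q$ such that $x\in N[g]$.
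\end{theorem}

The poset is the extender algebra. To define it, work in a model where $\delta>\gamma$ is Woodin. A \textit{formula} is an element of $V_\delta$ built from atoms $v_\xi$, for $\xi<\gamma$, by negation and well-ordered disjunction. A set $y\subseteq\gamma$ satisfies $v_\xi$ if $\xi\in y$. Suppose $E\in V_\delta$ is nice with critical point $\mu>\gamma$, and $\vec\varphi$ is a $\mu$-sequence of formulas in $V_\mu$ such that $i_E(\vec\varphi)_\mu\in V_{\lh(E)}$. Then
\[ i_E(\vec\varphi)_\mu\ \rightarrow\ \bigvee_{\xi<\mu}\varphi_\xi \]
is an \textit{axiom} induced by $E$. A formula is \textit{consistent} if, after forcing with $\Col(\omega,\delta)$, some $y\subseteq\gamma$ satisfies it together with all the axioms. The \textit{extender algebra} $\Q$ consists of the consistent formulas, where $\varphi\le\psi$ if $\varphi\wedge\neg\psi$ is inconsistent.

\begin{lemma}\label{algebra}
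Suppose $\delta>\gamma$ is Woodin in an inner model $N$, and $x\subseteq\gamma$ satisfies all the axioms of $N$. Then the set $g$ of formulas of $N$ satisfied by $x$ is $N$-generic for the extender algebra of $N$, and $x\in N[g]$.
\end{lemma}

\begin{proof}
We first show, in $N$, that $\Q$ is $\delta$-c.c. Let $\vec\varphi$ be a $\delta$-sequence of consistent formulas. Since $\delta$ is Woodin, there is $\mu\in(\gamma,\delta)$ which is ${<}\delta$-strong for $\vec\varphi$ and has $\varphi_\xi\in V_\mu$ for all $\xi<\mu$. Let $\nu$ be the least inaccessible above $\mu$ and the rank of $\varphi_\mu$. From a sufficiently strong embedding derive an extender $E$ of length $\nu$ with $V_\nu\subseteq\Ult(V,E)$ and $i_E(\vec\varphi\res\mu)_\mu=\varphi_\mu$. Since $\nu$ is not a limit of inaccessibles, it is not measurable and differs from $i_E(\mu)$. So $E$ is nice. By the axiom for $E$ and $\vec\varphi\res\mu$, a witness to the consistency of $\varphi_\mu$ also satisfies some $\varphi_\xi$ with $\xi<\mu$. Thus $\vec\varphi$ is not an antichain.

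Every member of $g$ is consistent in $N$, by $\Sigma^1_1$ absoluteness between $N[h]$ and $V[h]$, where $h$ collapses $\delta$. It follows that $g$ is a filter. If $D\in N$ is a maximal antichain, then $\bigvee D$ is a formula by the chain condition, and its negation is inconsistent. So $x$ satisfies $\bigvee D$, and $g$ meets $D$. Finally $x=\{\xi:v_\xi\in g\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{woodin}]
We build a nice tree on $M$ above $\gamma$, choosing any cofinal well-founded branch at limit stages. Call an extender \textit{bad} in $M_\alpha$ if it induces an axiom of $M_\alpha$, for $i_{0\alpha}(\delta)$, which $x$ does not satisfy. If there is no bad extender, we stop and apply Lemma \ref{algebra} to $N=M_\alpha$. Otherwise let $E_\alpha$ be a bad extender $E$ for which the pair $(\lh(E),i_E(\lh(E)))$, computed in $M_\alpha$, is lexicographically least.

We check that the lengths increase. Suppose $\alpha$ is least such that $\lh(E_\alpha)\le\lh(E_\beta)$ for some $\beta<\alpha$. The inequality cannot be strict for any $\beta$, since $E_\alpha$ would then be bad in $M_\beta$ and shorter than $E_\beta$. So $\alpha=\beta+1$ and both extenders have the same length $\nu$. The models $M_\alpha$ and $\Ult(M_\beta,E_\beta)$ have the same $V_{\nu+1}$, so $E_\alpha\in M_\beta$. It is bad there, and $i_{E_\alpha}(\nu)$ has the same value in $M_\alpha$ and $M_\beta$, because the functions involved lie in their common $V_\nu$. But
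\[ i_{E_\alpha}(\nu)<(\nu^+)^{M_\alpha}\le i_{E_\beta}(\cp(E_\beta))<i_{E_\beta}(\nu), \]
contrary to the choice of $E_\beta$.

Let $\Theta=|\delta|^+$, and suppose the construction does not stop before $\Theta$. The resulting tree has a cofinal branch $b$, which is club in $\Theta$. By induction, $V^{M_\alpha}_{i_{0\alpha}(\delta)}$ has size $|\delta|$ for every $\alpha<\Theta$. For $\alpha\in b$ let $\varepsilon(\alpha)+1$ be the next element of $b$, and let $\vec\varphi^{\,\alpha}$ be a sequence witnessing that $E_{\varepsilon(\alpha)}$ is bad. Since $\cp(E_{\varepsilon(\alpha)})<\lh(E_\alpha)$, this sequence belongs to $M_\alpha$. When $\alpha$ is a limit, it has a preimage in an earlier model on $b$. By Fodor's lemma and the bound on size, there are $\alpha<\alpha'$ in $b$ with $i_{\alpha\alpha'}(\vec\varphi^{\,\alpha})=\vec\varphi^{\,\alpha'}$.

Put $\varepsilon=\varepsilon(\alpha)$ and $\mu=\cp(E_\varepsilon)$. The image of $\vec\varphi^{\,\alpha}$ under the ultrapower by $E_\varepsilon$ is the same over $M_\alpha$ as over $M_\varepsilon$. So the formula $\chi=i_{\alpha,\varepsilon+1}(\vec\varphi^{\,\alpha})_\mu$ is satisfied by $x$ and has rank less than $\lh(E_\varepsilon)$. The map $i_{\varepsilon+1,\alpha'}$ fixes $\mu$ and $\chi$, so $\chi$ is a term of $\vec\varphi^{\,\alpha'}$. But $x$ satisfies no term of $\vec\varphi^{\,\alpha'}$, since it fails the corresponding axiom. This is a contradiction.
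\end{proof}

\section{\textbf{Strongly compact cardinals}}

In this section we show that a strongly compact limit of Woodin cardinals is supercompact up to small forcing over the target model. Recall that $\kappa$ is \textit{$\lambda$-strongly compact} if $P_\kappa\lambda$ carries a $\kappa$-complete fine ultrafilter. The ultrapower $j:V\to M$ then has critical point $\kappa$, the model $M$ is closed under $\kappa$-sequences, and $j''\lambda$ is contained in a set of $M$ whose size in $M$ is less than $j(\kappa)$. The cardinal $\kappa$ is \textit{$\lambda$-supercompact} if the ultrafilter can be taken to be normal, and in that case $j''\lambda\in M$.

\begin{definition}
A cardinal $\kappa$ is latently $\lambda$-supercompact if there are, in $V$, an elementary embedding $j:V\to N$ with $N$ transitive, $\cp(j)=\kappa$ and $j(\kappa)>\lambda$, a poset $\Q\in V^N_{j(\kappa)}$, and an $N$-generic filter $g\subseteq\Q$ such that $j''\lambda\in N[g]$. It is latently supercompact if this holds for every $\lambda\ge\kappa$.
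\end{definition}

The embedding can be replaced with the ultrapower by a sufficiently long derived extender, so the definition is first order. An embedding which works for $\lambda$ also works for all smaller cardinals.

\begin{theorem}\label{latent}
Assume short CBH. Suppose $\kappa$ is a limit of Woodin cardinals, $\lambda\ge2^\kappa$ is regular, and $\kappa$ is $(2^\lambda)^+$-strongly compact. Then $\kappa$ is latently $\lambda$-supercompact.
\end{theorem}

We will apply Theorem \ref{woodin} to a strong compactness ultrapower $M$. The trees which arise need not be short and need not belong to $M$, so short CBH does not apply to them directly. The next two lemmas deal with this. The first is a form of the hull condensation argument familiar from inner model theory; compare \cite{Steel2}. By a \textit{hull} for a tree $\T$ on $M$ we mean a set $X$ which is $\Sigma_n$-elementary in $V$, for a sufficiently large fixed $n$, and which contains $\T$ and the parameter defining $M$.

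\begin{lemma}\label{hull}
Let $\T$ be a putative nice tree on $M$ above $\kappa$, of length $\eta$. Let $X$ be a hull for $\T$, and let $\pi:\bar\eta\to X\cap\eta$ be the increasing enumeration. Then there is a putative nice tree $\T_X$ on $M$ above $\kappa$, of length $\bar\eta$, whose tree order is the pullback of $<_\T$ by $\pi$. If $\T$ has a last model, then it is well-founded if and only if the last model of $\T_X$ is. If $\T'\in X$ is an initial segment of $\T$, then $\T'_X$ is an initial segment of $\T_X$.
\end{lemma}

\begin{proof}
Write $M_\xi$, $E_\xi$, $i_{\xi\xi'}$ for the objects of $\T$. By recursion we define the objects $\bar M_\alpha$, $\bar E_\alpha$, $\bar\imath_{\beta\alpha}$ of $\T_X$, together with elementary maps $\psi_\alpha:\bar M_\alpha\to M_{\pi(\alpha)}$, such that:
\begin{enumerate}
\item[(a)] $\psi_\alpha\circ\bar\imath_{\beta\alpha}=i_{\pi(\beta)\pi(\alpha)}\circ\psi_\beta$ whenever $\pi(\beta)<_\T\pi(\alpha)$;
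\item[(b)] $X\cap M_{\pi(\alpha)}$ is contained in the range of $\psi_\alpha$;
\item[(c)] for $\beta<\alpha$, we have $\psi_\beta(\bar E_\beta)=E_{\pi(\beta)}$, and $\psi_\alpha$ agrees with $\psi_\beta$ on sets of rank less than $\lh(\bar E_\beta)$.
\end{enumerate}
For an ill-founded last model, (b) refers to the elements which have a representative in $X$. Let $\psi_0$ be the identity on $M$.

Suppose $\psi_\alpha$ is defined and $\alpha+1<\bar\eta$, so that $\pi(\alpha+1)=\pi(\alpha)+1$. By (b) we can put $\bar E_\alpha=\psi_\alpha^{-1}(E_{\pi(\alpha)})$, and this extender is nice in $\bar M_\alpha$. By (a) with $\beta=0$, the map $\psi_\alpha$ fixes all ordinals $\le\kappa$. Hence $\cp(\bar E_\alpha)>\kappa$.

To see that the lengths increase, let $\beta<\alpha$. By (b), $\lh(E_{\pi(\beta)})=\psi_\alpha(\zeta)$ for some $\zeta$, and $\zeta<\lh(\bar E_\alpha)$. If $\zeta<\lh(\bar E_\beta)$, then (c) gives $\psi_\alpha(\zeta)=\psi_\beta(\zeta)<\lh(E_{\pi(\beta)})$, which is false. So $\lh(\bar E_\beta)\le\zeta<\lh(\bar E_\alpha)$.

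Next, for every $\beta\le\alpha$,
\[ \cp(\bar E_\alpha)<\lh(\bar E_\beta)\iff\cp(E_{\pi(\alpha)})<\lh(E_{\pi(\beta)}). \]
The forward direction follows from (c). For the converse, use (b) to write $\cp(E_{\pi(\alpha)})=\psi_\beta(\zeta)$, where $\zeta<\lh(\bar E_\beta)$. Then $\psi_\alpha(\zeta)=\psi_\beta(\zeta)$, and so $\zeta=\cp(\bar E_\alpha)$. Now the $<_\T$-predecessor of $\pi(\alpha)+1$ belongs to $X$, so it is $\pi(\beta)$ for some $\beta$. By the equivalence, this $\beta$ is the predecessor of $\alpha+1$ required in a nice tree. Let $\bar M_{\alpha+1}=\Ult(\bar M_\beta,\bar E_\alpha)$, and define
\[ \psi_{\alpha+1}([a,f]_{\bar E_\alpha})=[\psi_\alpha(a),\psi_\beta(f)]_{E_{\pi(\alpha)}}. \]
The maps $\psi_\alpha$ and $\psi_\beta$ agree on sets of rank at most $\cp(\bar E_\alpha)$. So \L o\'s's theorem shows that $\psi_{\alpha+1}$ is well defined and elementary. Taking $f$ constant gives (a), and taking $f$ to be the identity gives (c). An element of $X\cap M_{\pi(\alpha)+1}$ has a representative $(a,f)$ in $X$, which gives (b).

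Suppose $\alpha<\bar\eta$ is a limit. Then $\pi(\alpha)$ is a limit, and by the elementarity of $X$ the set $\{\beta:\pi(\beta)<_\T\pi(\alpha)\}$ is cofinal in $\alpha$. Let $\bar M_\alpha$ be the direct limit along this branch, and let $\psi_\alpha$ be the map determined by (a). An element of $X\cap M_{\pi(\alpha)}$ has the form $i_{\xi,\pi(\alpha)}(z)$ with $\xi,z\in X$, which gives (b). Given $\beta<\alpha$, choose $\varepsilon\ge\beta$ with $\varepsilon+1$ on the branch. The maps $\bar\imath_{\varepsilon+1,\alpha}$ and $i_{\pi(\varepsilon)+1,\pi(\alpha)}$ fix the sets of rank less than $\lh(\bar E_\varepsilon)$ and $\lh(E_{\pi(\varepsilon)})$ respectively. So $\psi_\alpha$ agrees with $\psi_{\varepsilon+1}$ below rank $\lh(\bar E_\varepsilon)$, which gives (c).

The construction involves no choices, so it respects initial segments. If $M_{\pi(\alpha)}$ is well-founded, then so is $\bar M_\alpha$, which embeds into it. If it is ill-founded, then $X$ contains a descending $\omega$-sequence of representatives, and by (b) this pulls back to a descending sequence in $\bar M_\alpha$.
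\end{proof}

\begin{lemma}\label{iterable}
Suppose $\kappa$ is $\theta$-strongly compact, and $M$ is an inner model which is closed under ${<}\kappa$-sequences and satisfies short CBH. Then $M$ is iterable in $V$ for trees above $\kappa$ of length at most $\theta$.
\end{lemma}

\begin{proof}
Let $\T$ be a putative nice tree on $M$ above $\kappa$, of length $\eta\le\theta$. If $X$ is a hull for $\T$ of size less than $\kappa$, then $\T_X$ is short. It also belongs to $M$. Indeed, if an initial segment of $\T_X$ is in $M$, then its last model is contained in $M$, so the next extender is in $M$; at limits we use the closure of $M$. Thus short CBH in $M$ applies to $\T_X$. If $\eta=\alpha+2$, it follows from Lemma \ref{hull} that the last model of $\T$ is well-founded.

Suppose $\eta$ is a limit and $\cof(\eta)<\kappa$. Since $\kappa$ is inaccessible, there is a hull $X$ of size less than $\kappa$ which is cofinal in $\eta$ and closed under $\omega$-sequences. Let $c$ be a cofinal well-founded branch of $\T_X$, and let $b$ be the downward closure of $\pi''c$ in $<_\T$. Then $b$ is a cofinal branch of $\T$, and $b\cap X=\pi''c$. If $\cof(\eta)>\omega$, then $b$ is well-founded. If $\cof(\eta)=\omega$, then $b$ is generated by an $\omega$-sequence from $X$, so $b\in X$. In that case $X$ is a hull for the putative tree $\T\cat b$, and $(\T\cat b)_X=\T_X\cat c$. So $b$ is well-founded by Lemma \ref{hull}.

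Suppose finally that $\cof(\eta)\ge\kappa$. Here we use the usual argument for threading a coherent sequence. Let $k$ be a $\theta$-strong compactness embedding, and let $\eta^*=\sup k''\eta$. The covering property gives $\eta^*<k(\eta)$. The predecessors of $\eta^*$ in the order $k(<_\T)$ form a club in $\eta^*$. The set $k''\eta$ is unbounded in $\eta^*$ and closed under suprema of $\omega$-sequences, and $\eta^*$ has uncountable cofinality. So these two sets meet unboundedly. Therefore the set of $\alpha<\eta$ such that $k(\alpha)$ precedes $\eta^*$ in $k(<_\T)$ is a cofinal branch of $\T$. It is well-founded since $\cof(\eta)>\omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{latent}]
Let $j_0:V\to M$ be the ultrapower by a $\kappa$-complete fine ultrafilter on $P_\kappa\lambda$. There are $\gamma<j_0(\kappa)$ and a function $e\in M$ with domain $\gamma$ whose range contains $j_0''\lambda$. Note that $\gamma\ge\lambda$. Let
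\[ x=\{\xi<\gamma: e(\xi)\in j_0''\lambda\}. \]
By elementarity, $M$ satisfies short CBH and has a Woodin cardinal $\delta$ with $\gamma<\delta<j_0(\kappa)$. We have $\lambda^{<\kappa}=\lambda$ by \cite{Solovay}, so $|\delta|\le|j_0(\kappa)|\le2^\lambda$. By Lemma \ref{iterable}, the hypothesis of Theorem \ref{woodin} holds. Let $i:M\to N$, $\Q$ and $g$ be given by that theorem for $x$, and let $j=i\circ j_0$.

Then $\cp(j)=\kappa$ and $j(\kappa)>i(\delta)>\lambda$, so $\Q\in V^N_{j(\kappa)}$. Since $i$ fixes the ordinals below $\gamma$,
\[ j''\lambda=\{i(e(\xi)):\xi\in x\}=\{i(e)(\xi):\xi\in x\}. \]
Both $i(e)$ and $x$ belong to $N[g]$, and so $j''\lambda\in N[g]$.
\end{proof}

\section{\textbf{Latently supercompact cardinals}}

In this section, latent supercompactness is turned into supercompactness by forcing. No branch hypothesis is used.

\begin{theorem}\label{forcing}
If $\lambda\ge2^\kappa$ and $\kappa$ is latently $\lambda$-supercompact, then there is a $\kappa^+$-c.c.\ forcing of size at most $2^\kappa$ which makes $\kappa$ $\lambda$-supercompact. If $\kappa$ is latently supercompact, then there is a single such forcing which makes $\kappa$ supercompact.
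\end{theorem}

Given $j:V\to N$ with $j''\lambda\in N[g]$, we want a forcing $\R$ such that $j(\R)$ can add $g$ at $\kappa$. So $\R$ must force with reflections of $\Q$ at many places below $\kappa$. These posets have no closure that would allow an ordinary iteration. Instead we attach them to the points of a Radin sequence, and we use $g$ itself to measure sets of conditions. The use of a repeat point and the outline of the proof of Lemma \ref{prikry} come from Radin forcing \cite{Radin}, as presented in \cite{Gitik}. The role of $g$ resembles that of the guiding generics in \cite{FW}.

We define \textit{points} $t=(\alpha_t,\B_t,\Phi_t)$ by recursion on $\alpha_t$. For inaccessible $\alpha$, let $T_\alpha$ be the set of points which belong to $V_\alpha$, and let
\[ \A_\alpha=\prod_{u\in T_\alpha}\B_u \]
be the product Boolean algebra. Its elements can be thought of as Boolean-valued sets of points. For $A\in\A_\alpha$ and inaccessible $\beta\le\alpha$, write $A\res\beta$ for the restriction of $A$ to $T_\beta$. For $\eta<\alpha$, let $1_\eta\in\A_\alpha$ take the value $1$ at $u$ if $\alpha_u>\eta$, and $0$ otherwise. Define $\Box A,\Diamond A\in\A_\alpha$ by
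\[ (\Box A)(u)=\Phi_u(A\res\alpha_u),\qquad \Diamond A=\neg\Box\neg A. \]

\begin{definition}\label{point}
A point is a triple $(\alpha,\B,\Phi)$, where $\alpha$ is inaccessible, $\B$ is a complete Boolean algebra with $0\ne1$, and $\Phi:\A_\alpha\to\B$ satisfies
\begin{enumerate}
\item $\Phi(B\wedge B')=\Phi(B)\wedge\Phi(B')$;
\item $\Phi(1_\eta)=1$ for every $\eta<\alpha$;
\item $\Phi(B)\le\Phi(\Box B)$.
\end{enumerate}
\end{definition}

Call a filter on $\A_\alpha$ \textit{suitable} if it contains every $1_\eta$ and is closed under $\Box$. We allow the improper filter. Thus a point is a forcing together with a name for a suitable filter, and $\Phi(B)$ is the Boolean value of the statement that $B$ is in the filter.

If $j:V\to N$ has critical point $\kappa$, then $V_{\kappa+1}\subseteq N$. So $N$ computes $T_\kappa$, $\A_\kappa$ and $\Box$ correctly, and $j(A)\res\kappa=A$ for all $A\in\A_\kappa$. Let $F$ be a suitable filter on $\A_\kappa$. A \textit{$\lambda$-witness} for $F$ is a triple $(j,t,g)$ in $V$ such that $j:V\to N$ has critical point $\kappa$, $j(\kappa)>\lambda$, $t=(\kappa,\B,\Phi)\in j(T_\kappa)$, $g$ is an $N$-generic ultrafilter on $\B$, $j''\lambda\in N[g]$, and
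\[ F=\{B\in\A_\kappa:\Phi(B)\in g\}. \]
The \textit{measure} of the witness is
\[ W=\{A\in\A_\kappa: j(A)(t)\in g\}. \]
The \textit{diagonal meet} of a family $\langle A_z:z\in V_\kappa\rangle$ from $\A_\kappa$ is the element whose value at $u$ is $\bigwedge\{A_z(u):z\in V_{\alpha_u}\}$.

\begin{lemma}\label{witness}
Suppose $\lambda\ge2^\kappa$ and $\kappa$ is latently $\lambda$-supercompact. Then every suitable filter $F$ on $\A_\kappa$ has a $\lambda$-witness. The measure $W$ of any witness for $F$ is a $\kappa$-complete ultrafilter which contains every $1_\eta$ and is closed under diagonal meets. Moreover, $\Box A\in W$ if and only if $A\in F$.
\end{lemma}

\begin{proof}
Take $j:V\to N$, $\Q$ and $g$ from the definition of latent supercompactness, and replace $\Q$ with its Boolean completion $\B$ in $N$. Every $y\subseteq\lambda$ belongs to $N[g]$, since $y=\{\xi:j(\xi)\in j(y)\}$ and $j\res\lambda$ enumerates $j''\lambda$. The filter $F$ is a subset of $V_{\kappa+1}$, so it is coded by a subset of $\lambda$, and hence $F\in N[g]$. Choose a name $\dot F\in N$ for it. We may assume that $\dot F$ is forced to be a suitable filter on $\A_\kappa$, by letting it name the improper filter wherever it is not one. Let $\Phi(B)$ be the Boolean value of $\check B\in\dot F$. Then $t=(\kappa,\B,\Phi)$ is a point of $N$ of rank less than $j(\kappa)$, and $(j,t,g)$ is a $\lambda$-witness for $F$.

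For any witness, $A\mapsto j(A)(t)$ is a Boolean homomorphism which sends each $1_\eta$ to $1$. So $W$ is an ultrafilter containing each $1_\eta$. If $A$ is the diagonal meet of members $A_z$ of $W$, then $j(A)(t)=\bigwedge_{z\in V_\kappa}j(A_z)(t)$. This is the meet of a family which lies in $N$ and is contained in $g$, so it is in $g$. The same argument gives $\kappa$-completeness. Finally, $j(\Box A)(t)=\Phi(j(A)\res\kappa)=\Phi(A)$.
\end{proof}

We now assume one of the two hypotheses of Theorem \ref{forcing} and define a sequence of measures. Given $W_{\tau'}$ for $\tau'<\tau$, let
\[ F_\tau=\bigcap_{\tau'<\tau}W_{\tau'}, \]
with $F_0=\A_\kappa$. Let $W_\tau$ be the measure of a $\lambda$-witness for $F_\tau$. This is possible because $F_\tau$ is suitable: if $A\in F_\tau$ and $\tau'<\tau$, then $A\in F_{\tau'}$, and so $\Box A\in W_{\tau'}$. When $\kappa$ is latently supercompact, we require that for every $\lambda$, $W_\tau$ is the measure of some $\lambda$-witness for $F_\tau$. Such a measure exists because there is only a set of candidates, so one of them occurs for unboundedly many $\lambda$. All choices are made by a fixed well-ordering of the power set of $\A_\kappa$.

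The filters $F_\tau$ decrease, so there is $\rho$ with $F_{\rho+1}=F_\rho$. Put $F=F_\rho$. Then
\[ F\subseteq W_\rho. \]
In particular $F$ is proper. It is also suitable, $\kappa$-complete, and closed under diagonal meets.

We can now define the forcing. A \textit{block} at a point $t\in T_\kappa$ is a triple $(t,q,B)$ with $B\in\A_{\alpha_t}$, $q\in\B_t$ and $0<q\le\Phi_t(B)$. The block \textit{comes from} $A\in\A_\alpha$ if
\[ t\in T_\alpha,\qquad q\le A(t),\qquad B\le A\res\alpha_t. \]
A \textit{stem} is a finite sequence of blocks, possibly empty, whose points satisfy $t_i\in V_{\alpha_{t_{i+1}}}$. Note that if $s\cat(t,q,B)$ is a stem, then $s\in V_{\alpha_t}$. A stem $s'$ \textit{refines} $s$, written $s'\preceq s$, if the following hold.
\begin{enumerate}
\item For each block $(t,q,B)$ of $s$, there is a block $(t,q',B')$ of $s'$ with $q'\le q$ and $B'\le B$.
\item Every other block of $s'$ is followed, somewhere later in $s'$, by a block at a point of $s$. It comes from $B$, where $(t,q,B)$ is the block of $s$ at the first such point.
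\end{enumerate}
Thus $s'$ and $s$ end at the same point, or both are empty.

\begin{definition}
Conditions in $\R$ are pairs $(s,A)$, where $s$ is a stem and $A\in F$. The extensions of $(s,A)$ are the conditions $(s'\cat r,A')$ such that $s'\preceq s$, every block of $r$ comes from $A$, and $A'\le A$.
\end{definition}

Suppose $(t,q,B)$ comes from $A$. Then so does every block obtained by decreasing $q$ and $B$, and so does every block which comes from $B$. It follows that both orders are transitive. There are $\kappa$ stems, and conditions with the same stem are compatible. So $\R$ is $\kappa^+$-c.c.\ and has size at most $2^\kappa$.

The following lemma is the Prikry property for $\R$.

\begin{lemma}\label{prikry}
For every sentence $\varphi$ of the forcing language there is $A\in F$ such that, for every stem $s$, either $(s,A)\Vdash\neg\varphi$, or there is $s'\preceq s$ with $(s',A)\Vdash\varphi$.
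\end{lemma}

\begin{proof}
Call a stem $s$ \textit{good} if $(s,A_s)\Vdash\varphi$ for some $A_s\in F$. Let $A^0\in F$ be the diagonal meet of such witnesses, using $1$ at all other indices. Then $(s,A^0)\Vdash\varphi$ for every good $s$. To see this, let $\eta$ be the rank of $s$, so that $A^0\wedge1_\eta\le A_s$. If $(s'\cat r,A')$ extends $(s,A^0)$, then every block $(t,q,B)$ of $r$ has $\alpha_t>\eta$. So we may replace each such $B$ with $B\wedge1_\eta$, and $A'$ with $A'\wedge 1_\eta$. The resulting condition extends $(s,A_s)$.

For a stem $s$, define $D_s\in\A_\kappa$ by
\[ D_s(u)=\bigvee\{q: s\cat(u,q,B)\text{ is a good stem for some }B\}. \]

\textit{Claim.} If $D_s\in W_\tau$ for some $\tau<\rho$, then $s$ is good.

Let $(j,t,g)$ be a witness for $F_\tau$ with measure $W_\tau$. We have $j(s)=s$ and $j(D_s)(t)\in g$. By genericity there are $q^*\in g$ and $B^*\in\A_\kappa$ such that $s\cat(t,q^*,B^*)$ belongs to the image under $j$ of the set of good stems. Since $q^*\le\Phi_t(B^*)$, we have $B^*\in F_\tau$. Define $C\in\A_\kappa$ by
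\[ C(u)=\bigvee\{q: s\cat(u,q,B^*\res\alpha_u)\text{ is a good stem}\}. \]
Since $j(B^*)\res\kappa=B^*$, we have $j(C)(t)\ge q^*$, and so $C\in W_\tau$. Put $L=B^*\wedge\Box B^*$. For $\tau'<\tau$ we have $L\in W_{\tau'}$, because $F_\tau$ is suitable. For $\tau'>\tau$ we have $\neg C\notin F_{\tau'}$, so $\Diamond C\in W_{\tau'}$ by Lemma \ref{witness}. Therefore
\[ A^1=A^0\wedge(L\vee C\vee\Diamond C)\in F. \]
We show that $(s,A^1)\Vdash\varphi$, by strengthening an arbitrary extension $(s'\cat r,A')$ of it until it forces $\varphi$.

Write $r=\langle(t_i,q_i,B_i):i<m\rangle$ and $\alpha_i=\alpha_{t_i}$. Decrease each $q_i$ so that it lies below one of $L(t_i)$, $C(t_i)$ and $(\Diamond C)(t_i)$. Let $k$ be least such that $q_k\not\le L(t_k)$, or let $k=m$ if there is none. For $i<k$ we have $q_i\le B^*(t_i)\wedge\Phi_{t_i}(B^*\res\alpha_i)$. So we may replace $B_i$ with $B_i\wedge(B^*\res\alpha_i)$, and then all blocks of $r\res k$ come from $B^*$.

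Next we arrange that $k<m$ and $q_k\le C(t_k)$. If this is not already so, there are two cases. If $k=m$, let $\alpha=\kappa$ and $B=A'$. If $k<m$ and $q_k\le(\Diamond C)(t_k)$, let $\alpha=\alpha_k$ and $B=B_k$. In both cases let $\eta<\alpha$ be the rank of $s'\cat(r\res k)$, and put
\[ Y=B\wedge\Box B\wedge1_\eta\wedge(C\res\alpha)\in\A_\alpha. \]
In the first case $Y\in W_\tau$, so $Y\ne0$. In the second case Definition \ref{point} gives $q_k\le\Phi_{t_k}(B\wedge\Box B\wedge1_\eta)$, while $q_k\wedge\Phi_{t_k}(\neg C\res\alpha)=0$. Since $\Phi_{t_k}$ preserves order, again $Y\neq0$. Choose $u\in T_\alpha$ with $Y(u)\ne0$. Then $(u,Y(u),B\res\alpha_u)$ is a block which comes from $B$, and $\alpha_u>\eta$, and $Y(u)\le C(u)$. Insert this block directly after $r\res k$ and renumber. The new condition extends the old one, so all its blocks after $s'$ still come from $A^1$.

Now $q_k\le C(t_k)$. So there is $q$, compatible with $q_k$, such that
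\[ s^*=s\cat(t_k,q,B^*\res\alpha_k) \]
is a good stem. Replace $q_k$ with $q_k\wedge q$, and $B_k$ with $B_k\wedge(B^*\res\alpha_k)$. The result is a block by Definition \ref{point}(1). We now have $s'\cat(r\res(k+1))\preceq s^*$. The remaining blocks come from $A^0$, and $A'\le A^0$. So our condition extends $(s^*,A^0)$ and forces $\varphi$. This proves the claim.

By the claim, $\neg D_s\in F$ whenever $s$ is not good. Let $A\in F$ be the meet of $A^0$ with the diagonal meet of these elements. Suppose $(s,A)$ does not force $\neg\varphi$. Then some extension $(s'\cat r,A')$ forces $\varphi$, so $s'\cat r$ is good. Let $k$ be least such that $s'\cat(r\res k)$ is good. Suppose $k>0$, and write this stem as $s''\cat(t,q,B)$. Then $q\le D_{s''}(t)$. But $s''$ is not good and belongs to $V_{\alpha_t}$, so $q\le A(t)\le\neg D_{s''}(t)$. This contradicts $q>0$. Hence $s'$ is good, and $(s',A)\Vdash\varphi$.
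\end{proof}

\begin{proof}[Proof of Theorem \ref{forcing}]
Let $G\subseteq\R$ be $V$-generic. Fix a $\lambda$-witness $(j,t,g)$ for $F=F_\rho$ with measure $W_\rho$, where $j:V\to N$ and $t=(\kappa,\B,\Phi)$. If $\kappa$ is latently supercompact, such a witness exists for every $\lambda$. So for both parts of the theorem it suffices to show that $\kappa$ is $\lambda$-supercompact in $V[G]$.

Let $\mathbb{L}\in N$ be the set of stems of $j(\R)$ which end at the point $t$, ordered by refinement. Its members have the form $s\cat(t,q,B)$, where $s$ is a stem of $\R$. When $B,B'\in F$, the definitions give
\[ s'\cat(t,q',B')\preceq s\cat(t,q,B)\iff q'\le q\text{ and }(s',B')\le(s,B)\text{ in }\R. \]
In $V[G]$, let
\[ K=\{s\cat(t,q,B)\in\mathbb{L}: q\in g\text{ and }(s,B)\in G\}. \]
This set is directed, because $G$ and $g$ are filters and $\Phi(B)\in g$ for all $B\in F$.

We check that $K$ meets every dense set $D\subseteq\mathbb{L}$ in $N$. Let $(s,B)\in\R$. Consider the set of $q$ such that some $s'\cat(t,q,B')\in D$ refines $s\cat(t,\Phi(B),B)$. It belongs to $N$ and is dense below $\Phi(B)\in g$, so it contains some $q\in g$. For the corresponding $s'$ and $B'$ we have $\Phi(B')\in g$, so $B'\in F$ and $(s',B')\le(s,B)$. Therefore
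\[ \{(s',B')\in\R: s'\cat(t,q,B')\in D\text{ for some }q\in g\} \]
is dense in $\R$. This set belongs to $V$, because $g$ does. So $G$ meets it, and $K$ meets $D$. Since $K$ is directed, it also meets every set in $N$ which is dense below a member of $K$.

Call a sentence of the forcing language of $j(\R)$ \textit{accepted} if it is forced over $N$ by $(\ell,A)$ for some $\ell\in K$ and $A\in j(F)$. We need three facts.

\smallskip
(A) The accepted sentences are closed under conjunction and logical consequence, and no contradiction is accepted. This holds because $K$ and $j(F)$ are directed.

\smallskip
(B) If some $(s,A)\in G$ forces $\varphi(\dot a)$, then $\varphi(j(\dot a))$ is accepted. Indeed, $A\in F\subseteq W_\rho$, so $q=\Phi(A)\wedge j(A)(t)$ belongs to $g$. Then $\ell=s\cat(t,q,A)$ is in $K$, and its last block comes from $j(A)$. So $(\ell,j(A))$ extends $(s,j(A))=j((s,A))$.

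\smallskip
(C) If $I\in N$ has size less than $j(\kappa)$ in $N$, and $\exists\zeta\in\check I\,\varphi(\zeta)$ is accepted, then $\varphi(\check\zeta)$ is accepted for some $\zeta\in I$. To see this, let $(\ell,A)$ witness the acceptance. In $N$, choose $A_\zeta\in j(F)$ as in Lemma \ref{prikry} for each sentence $\varphi(\check\zeta)$. By $j(\kappa)$-completeness, $A^*=A\wedge\bigwedge_{\zeta\in I}A_\zeta$ is in $j(F)$. For any $\ell'\preceq\ell$ there is $\zeta\in I$ such that $(\ell',A^*)$ does not force $\neg\varphi(\check\zeta)$. Then $(\ell',A_\zeta)$ does not force it either, so there is $\ell''\preceq\ell'$ with $(\ell'',A_\zeta)\Vdash\varphi(\check\zeta)$. The stems $\ell''$ obtained in this way form a set in $N$ which is dense below $\ell$. So one of them is in $K$.

\smallskip
Next we give $j''\lambda$ a $j(\R)$-name. In $N[g]$ this set has order type $\lambda<j(\kappa)$, and $\B$ has size less than $j(\kappa)$ in $N$. So there is $I\in N$, of size less than $j(\kappa)$ in $N$, with $j''\lambda\subseteq I\subseteq j(\lambda)$. There is also a sequence $\langle b_\zeta:\zeta\in I\rangle\in N$ of elements of $\B$ such that $j''\lambda=\{\zeta\in I:b_\zeta\in g\}$. Let
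\[ \dot x=\{(\check\zeta,p):\zeta\in I,\text{ and }p\in j(\R)\text{ has a block }(t,q,B)\text{ with }q\le b_\zeta\}. \]
This name belongs to $N$ and is forced to be a subset of $I$. A condition has at most one block at $t$, so a condition with a block $(t,q,B)$ where $q\le\neg b_\zeta$ forces $\check\zeta\notin\dot x$. It follows that $\check\zeta\in\dot x$ is accepted if and only if $\zeta\in j''\lambda$.

In $V[G]$ let $P$ be the set of subsets of $\lambda$ of order type less than $\kappa$, and let $\dot P$ be the canonical name for it. Since $\otp(I)<j(\kappa)$, it is forced that $\dot x\in j(\dot P)$. Define, in $V[G]$,
\[ U=\{\dot Z_G\subseteq P:\text{ the sentence }\dot x\in j(\dot Z)\text{ is accepted}\}. \]
By (A) and (B), membership in $U$ does not depend on the choice of name, and $U$ is a proper filter on $P$. It is fine, because $j(\xi)\in\dot x$ is accepted for each $\xi<\lambda$. Also by (A) and (B), if $f=\dot f_G$ is a function on $P$ and $j(\dot f)(\dot x)=j(\xi)$ is accepted, then $f$ has the constant value $\xi$ on a set in $U$.

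Suppose $f:P\to\eta$ with $\eta<\kappa$. By (C) applied to $\eta=j(\eta)$, there is $\xi<\eta$ such that $j(\dot f)(\dot x)=\xi=j(\xi)$ is accepted. Thus $U$ is an ultrafilter closed under intersections of any length less than $\kappa$.

Suppose $f(z)\in z$ for every nonempty $z\in P$. By (C) applied to $I$, there is $\zeta\in I$ such that $j(\dot f)(\dot x)=\zeta$ and $\zeta\in\dot x$ are both accepted. Then $\zeta=j(\xi)$ for some $\xi<\lambda$, and $f$ is constant on a set in $U$. Thus $U$ is normal.

Finally, by fineness and completeness, the map $z\mapsto\otp(z)$ projects $U$ to a nonprincipal ultrafilter on $\kappa$ which is closed under intersections of length less than $\kappa$. So $\kappa$ is still a cardinal in $V[G]$, and $P=P_\kappa\lambda$ there. Hence $U$ witnesses that $\kappa$ is $\lambda$-supercompact in $V[G]$.
\end{proof}

\section{\textbf{Supercompact cardinals}}

This section begins with the main theorem, which also holds degree by degree.

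\begin{theorem}\label{main}
Assume short CBH, and let $\kappa$ be a limit of Woodin cardinals.
\begin{enumerate}
\item If $\kappa$ is strongly compact, then there is a $\kappa^+$-c.c.\ forcing of size at most $2^\kappa$ which makes $\kappa$ supercompact.
\item If $\lambda\ge2^\kappa$ is regular and $\kappa$ is $(2^\lambda)^+$-strongly compact, then there is such a forcing which makes $\kappa$ $\lambda$-supercompact.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem \ref{latent}, $\kappa$ is latently supercompact in the first case, and latently $\lambda$-supercompact in the second. Apply Theorem \ref{forcing}.
\end{proof}

The cardinal $\kappa$ can be very far from supercompact in the ground model. For example, the least measurable limit of supercompact cardinals is strongly compact \cite{Menas} and is a limit of Woodin cardinals, but its Mitchell rank is $1$. A strongly compact limit of Woodin cardinals also does not imply that there is any supercompact cardinal. Every measurable Woodin cardinal is a limit of Woodin cardinals, and it is consistent that the only strongly compact cardinal is the least measurable Woodin cardinal \cite{AS}.

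\begin{corollary}\label{equicon}
Over ZFC $+$ generic UBH, the following are equiconsistent.
\begin{enumerate}
\item There is a strongly compact limit of Woodin cardinals.
\item There is a strongly compact Woodin cardinal.
\item There is a supercompact cardinal.
\end{enumerate}
If ZFC proves either UBH or short CBH, then they are equiconsistent over ZFC.
\end{corollary}

\begin{proof}
A supercompact cardinal is strongly compact and Woodin, and a measurable Woodin cardinal is a limit of Woodin cardinals. So (3) implies (2), and (2) implies (1). Assume (1) and generic UBH. By Lemma \ref{ubh} and Theorem \ref{main}, (3) holds in a set forcing extension. Generic UBH holds there too, by its definition. For the last sentence, if ZFC proves UBH, then it proves generic UBH and hence short CBH. So in either case Theorem \ref{main} applies in every model of (1).
\end{proof}

Anything which can be forced from a supercompact cardinal can now be forced from our hypotheses. Here are three examples. The last one follows the forcing of this paper with a forcing from \cite{Carmody}, so that $\kappa$ is first raised and then lowered to an exact degree.

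\begin{corollary}
Assume short CBH, let $\kappa$ be a strongly compact limit of Woodin cardinals, and let $\lambda>\kappa$ be regular. Each of the following holds in some forcing extension.
\begin{enumerate}
\item Martin's Maximum holds, and $\kappa=\omega_2$.
\item The cardinal $\kappa$ is supercompact and remains so after any ${<}\kappa$-directed closed forcing.
\item The cardinal $\kappa$ is $\lambda$-supercompact but not $\lambda^+$-supercompact.
\end{enumerate}
\end{corollary}

\begin{proof}
First make $\kappa$ supercompact by Theorem \ref{main}. For (1) use \cite{FMS}, and for (2) use \cite{Laver}. For (3), $\lambda$ is still regular by the chain condition, so $\lambda^{<\kappa}=\lambda$ by \cite{Solovay}. Under this assumption, it is shown in \cite{Carmody}, using a theorem of Hamkins and Shelah, that adding a Cohen real and then a Cohen subset of $\lambda^+$ gives (3).
\end{proof}

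The last theorem is proved in ZFC. Let $\kappa$ be inaccessible and let $H\subseteq\Col(\omega,{<}\kappa)$ be $V$-generic. The \textit{Solovay model} at $\kappa$ is the class of sets which are hereditarily definable in $V[H]$ from reals and elements of $V$. We say that $\omega_1$ is \textit{supercompact} there if, for every $\lambda\ge\kappa$, that model has a countably complete normal fine ultrafilter on $P_{\omega_1}\lambda$. Takeuti \cite{Takeuti} showed that this holds when $\kappa$ is supercompact. Other models of ZF in which $\omega_1$ is supercompact can be obtained from less than a Woodin limit of Woodin cardinals \cite{BLS}. For the Solovay model, however, the full consistency strength is needed.

\begin{theorem}
If $\kappa$ is inaccessible and $\omega_1$ is supercompact in the Solovay model at $\kappa$, then $\kappa$ is supercompact in a forcing extension of $V$.
\end{theorem}

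\begin{proof}
Every set in the Solovay model is definable in $V[H]$ from parameters in $V[H\res\alpha]$, for some $\alpha<\kappa$. So there is a single $\alpha$ such that, for unboundedly many $\lambda$, some normal fine ultrafilter $\mu$ on $P_{\omega_1}\lambda$ in the Solovay model is definable in this way. The model $V[H]$ is a L\'evy collapse extension of $V[H\res\alpha]$, with the same Solovay model. So we may replace $V$ with $V[H\res\alpha]$. Below, \textit{definable} means definable in $V[H]$ from parameters in $V$. Fix $\lambda$ with a definable $\mu$. By Theorem \ref{forcing}, it is enough to show that $\kappa$ is latently $\lambda$-supercompact in $V$.

Form the ultrapower $j:V\to N$ by $\mu$, using all definable functions from $P_{\omega_1}\lambda$ to $V$. \L o\'s's theorem holds because witnesses can be chosen by a well-ordering in $V$. Every countable sequence of elements of $V$ in $V[H]$ is definable from a real and an element of $V$. So every countable sequence of our functions lies in the Solovay model, and $N$ is well-founded by the countable completeness of $\mu$. Take $N$ transitive. Its elements are hereditarily definable, so $N\subseteq V$ by homogeneity, and likewise $j$ is a class of $V$. By countable completeness, $j$ fixes the ordinals below $\kappa$. By fineness, the functions $z\mapsto\otp(z\cap\xi)$, for $\xi\le\lambda$, represent an increasing sequence of ordinals below $j(\kappa)$. So $\cp(j)=\kappa$ and $j(\kappa)>\lambda$.

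Each $z\in P_{\omega_1}\lambda$ is added by a forcing in $V_\kappa$. So there are, in $V$, a complete Boolean algebra $\B_z\in V_\kappa$ and a map $f_z:\lambda\to\B_z$ whose range completely generates $\B_z$, such that $z=f_z^{-1}[g_z]$ for some $V$-generic ultrafilter $g_z$ on $\B_z$. Choose the least such pair $(\B_z,f_z)$ in a fixed well-ordering from $V$. The ultrafilter $g_z$ is then unique, since a generic ultrafilter is determined by its restriction to a set of complete generators.

Let $\B=[z\mapsto\B_z]$ and $f=[z\mapsto f_z]$, and let
\[ g=\{[h]: h(z)\in g_z\text{ for $\mu$-almost all }z\}. \]
Then $\B\in V^N_{j(\kappa)}$, and $g$ is an ultrafilter on $\B$. It is $N$-generic: given a dense set $[z\mapsto D_z]$, let $h(z)$ be the least element of $D_z\cap g_z$. Since $g$ is a definable subset of $V$, it belongs to $V$. An ordinal $[h]$ is in $f^{-1}[g]$ if and only if $h(z)\in z$ for almost all $z$. By normality and fineness, this says that $f^{-1}[g]=j''\lambda$. So $j''\lambda\in N[g]$, as required.
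\end{proof}

Open Questions:\\

\noindent 1. Does ZFC prove that a strongly compact limit of Woodin cardinals is latently supercompact? Does this follow from the strategic branch hypothesis?\\
2. Does the consistency of a strongly compact cardinal imply the consistency of a strongly compact limit of Woodin cardinals?\\
3. Assuming short CBH, can two strongly compact limits of Woodin cardinals be made supercompact in the same forcing extension?

\end{document}
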